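\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newcommand{\BC}{\mathbb C}
\newcommand{\BF}{\mathbb F}
\newcommand{\BH}{\mathbb H}
\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\CB}{\mathcal B}
\newcommand{\CH}{\mathcal H}
\newcommand{\CM}{\mathcal M}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\tH}{\widetilde H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\wt}{wt}
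\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\mob}{mob}

\begin{document}

\title{A Proof of the Hausel--Rodriguez-Villegas Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the formula conjectured by Hausel and Rodriguez-Villegas for the mixed Hodge polynomial of the twisted $GL_r$ character variety of a closed surface. We also compute the perverse filtration on moduli spaces of parabolic Higgs bundles, in every genus and for every type of flags. The main step is a count of bundles with a nilpotent endomorphism and a section, whose local factors turn out to be Macdonald polynomials.
\end{abstract}

\section{Introduction}

The shuffle algebra of \cite{N} lies between two subjects. One is the study of vector bundles on curves over finite fields: the algebra is half of the elliptic Hall algebra of \cite{BS}, and its kernel $\omega$ is an inverse zeta function. The other is the study of Hilbert schemes of points and Macdonald polynomials, on which it acts by \cite{SV}. For curves of arbitrary genus $g$, the sharpest predicted link between these subjects is due to Hausel and Rodriguez-Villegas \cite{HR}, and was extended to $k$ punctures in \cite{HLR}. It involves the series:
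\begin{equation}\label{eqn:omega}
\Omega(u,v)=\sum_{\lambda}\prod_{\square\in\lambda}\frac{(u^{2a+1}-v^{2l+1})^{2g}}{(u^{2a+2}-v^{2l})(u^{2a}-v^{2l+2})}\prod_{i=1}^k\tH_\lambda[X_i;u^2,v^2]
\end{equation}
and its plethystic logarithm $\BH=(u^2-1)(1-v^2)\Log\Omega$. Here $a,l$ are the arm and leg of the box $\square$, and $\tH_\lambda$ is the modified Macdonald polynomial. Given partitions $\mu=(\mu^1,...,\mu^k)$ of $r$, let $\BH_\mu$ be the coefficient of $m_{\mu^1}[X_1]\cdots m_{\mu^k}[X_k]$ in $\BH$. We write $\BH_r$ when $k=1$ and $\mu^1=(r)$. Our main result is Conjecture 4.2.1 of \cite{HR}:

\begin{theorem}\label{thm:main}
Let $g\geq2$ and $\gcd(r,d)=1$. The character variety:
$$
M_B=\Big\{A_1,B_1,...,A_g,B_g\in GL_r(\BC)\ :\ \prod_j[A_j,B_j]=e^{2\pi i d/r}\Big\}/\!/GL_r(\BC)
$$
has cohomology of even weights, with mixed Hodge polynomial:
$$
\sum_{i,j}\dim\gr^W_{2i}H^j(M_B)\,s^it^j=(st^2)^{r^2(g-1)+1}\,\BH_r\Big(\sqrt s,\frac{-1}{t\sqrt s}\Big)
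$$
\end{theorem}

We deduce it from a statement about Higgs bundles. Take a smooth projective curve $C$ of genus $g$, with canonical bundle $K$ and distinct points $p_1,...,p_k$. Put $D=\sum p_i$ and $L=K(D)$. For $\gcd(r,d)=1$, let $M_\mu$ be the moduli space of stable pairs $(E,\phi:E\to E\otimes L)$ of rank $r$ and degree $d$, equipped with flags of type $\mu^i$ in $E|_{p_i}$, such that the residue of $\phi$ sends each step of the flag into the previous one. It has dimension $2e_\mu$, where:
$$
e_\mu=1+r^2(g-1)+\frac12\sum_i\Big(r^2-\sum_j(\mu^i_j)^2\Big)
$$
If $h$ is the Hitchin map, then $P_iH^*(M_\mu)$ denotes the image of the cohomology of ${}^p\tau_{\leq i+e_\mu}Rh_*\BQ$. This is the \textbf{perverse filtration}.

\begin{theorem}\label{thm:par}
If $k\geq1$ and $2g-2+k>0$, then for all $\mu$ we have:
$$
\sum_{i,j}\dim\gr^P_iH^j(M_\mu)\,s^it^j=(st^2)^{e_\mu}\,\BH_\mu\Big(\sqrt s,\frac{-1}{t\sqrt s}\Big)
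$$
Moreover, every coefficient of $\BH(u,-v)$ in the basis of products of Schur functions lies in $\mathbb Z_{\geq0}[u,v]$.
\end{theorem}

The last assertion contains the positivity conjecture of \cite{HLR}. The first gives the mixed Hodge conjecture of \cite{HLR} for any parabolic character variety for which $P=W$ is known, such as those treated in \cite{HMMS}. We do not prove any new case of $P=W$.

Several specializations were known before. The $E$-polynomials were computed in \cite{HR}, \cite{HLR}, and the case $r=2$ of Theorem \ref{thm:main} is in \cite{HR}. The Poincar\'e polynomials were found by Schiffmann \cite{S} and Mellit \cite{M2}, \cite{M3}. Mellit also showed that $\BH$ has polynomial coefficients \cite{M1}. The $P=W$ theorem of \cite{MaS}, \cite{HMMS} identifies the two filtrations above, but does not compute them. As far as we know, Theorem \ref{thm:main} was open for $r\geq3$.

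The idea of reaching \eqref{eqn:omega} through stable pairs is due to Chuang, Diaconescu and Pan \cite{CDP}, see also \cite{CDDP}. Their derivation assumes the refined Gopakumar--Vafa correspondence and a refined formula for stable pairs on a threefold. We replace the first assumption by the theorem of \cite{MY}, \cite{MiS}, which applies once the residues are generic. The use of generic residues and Springer theory to reach integral spectral curves follows \cite{HMMS}. We replace the second assumption by a direct count, Theorem \ref{thm:count}, which is the main new ingredient. The paper is arranged as follows:

\begin{itemize}
\item In Section \ref{sec:mac}, we collect two identities for Macdonald polynomials.
\item In Section \ref{sec:count}, we count bundles with a nilpotent endomorphism and a section, in terms of certain local series $F_\lambda$.
\item In Section \ref{sec:local}, we identify $F_\lambda$ with $\tH_\lambda$ up to a constant, and then find the constant.
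\item In Section \ref{sec:spec}, we deduce the number of points of relative Hilbert schemes of spectral curves.
\item In Section \ref{sec:perv}, we pass to cohomology and prove Theorems \ref{thm:main} and \ref{thm:par}.
\item Section \ref{sec:app} is an Appendix, which contains two deferred computations.
\end{itemize}

\section{The Macdonald Polynomials}\label{sec:mac}

\subsection{}
For a box of $\lambda$ we write $h=a+l+1$, and we put $n(\lambda)=\sum(i-1)\lambda_i=\sum_\square l$. The Hall pairing $\langle\cdot,\cdot\rangle$ is extended factorwise to several alphabets. Let $\Psi_n$ raise all variables to the $n$-th power, and let $\mob$ be the M\"obius function. Then:
$$
\Exp f=\exp\sum_{n\geq1}\frac{\Psi_nf}n,\qquad\Log f=\sum_{n\geq1}\frac{\mob(n)}n\Psi_n\log f
$$

We recall the following from \cite{GHT}, with $\kappa=(1-q_1)(1-q_2)$. In a single variable, $\tH_\lambda[x;q_1,q_2]=x^{|\lambda|}$. The Cauchy identity reads:
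\begin{equation}\label{eqn:cauchy}
e_r\Big[\frac{XY}\kappa\Big]=\sum_{|\lambda|=r}\frac{\tH_\lambda[X]\tH_\lambda[Y]}{\prod_\square(q_1^a-q_2^{l+1})(q_2^l-q_1^{a+1})}
\end{equation}
Let $D_0f$ be the constant term in $y$ of $f[X+\kappa/y]\Exp[-yX]$.\footnote{Up to normalization, this is the action on symmetric functions of the generator $u_{0,1}$ of \cite{N}. It is the only element of the elliptic Hall algebra that we need.} Then:
\begin{equation}\label{eqn:eigen}
D_0\tH_\lambda=(1-\kappa B_\lambda)\tH_\lambda,\qquad B_\lambda=\sum_{(i,j)\in\lambda}q_1^{j-1}q_2^{i-1}
\end{equation}

\subsection{}\label{sub:spec}
From now on $q_1=qz$ and $q_2=z^{-1}$, so that $q=q_1q_2$. Here $z$ is a formal variable, and $q$ is a prime power unless stated otherwise.

In terms of the integral forms, $\tH_\lambda=z^{-n(\lambda)}J_\lambda[X/(1-z);qz,z]$. Since $J_\lambda[X;0,0]=s_\lambda$, we have:
\begin{equation}\label{eqn:lowH}
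\tH_\lambda=z^{-n(\lambda)}(s_\lambda+O(z))
\end{equation}
The eigenvalues $B_\lambda=\sum q^{j-1}z^{j-i}$ remain distinct, because the coefficient of each power of $z$ determines the length of one diagonal of $\lambda$.

\begin{lemma}\label{lem:kernels}
Put $c_\lambda=z^{2n(\lambda)}\prod_\square(1-q^az^h)^{-1}(1-q^{a+1}z^h)^{-1}$. Then:
\begin{align}
\sum_\lambda c_\lambda\tH_\lambda[X]\tH_\lambda[Y]&=\Pi:=\Exp\Big[\frac{XY}{(1-z)(1-qz)}\Big]\label{eqn:k1}\\
\sum_\lambda c_\lambda B_\lambda\tH_\lambda[X]\tH_\lambda[Y]&=\Pi\cdot\Gamma,\qquad\Gamma:=\sum_{r\geq1}\frac{z^{1-r}e_r[X]e_r[Y]}{(1-z)(1-qz)}\label{eqn:k2}
\end{align}
\end{lemma}

\begin{proof}
We have $\Pi=\Exp[-XY/(z\kappa)]$, whose part of degree $r$ is $(-z)^{-r}e_r[XY/\kappa]$. The denominator in \eqref{eqn:cauchy} equals $(-z)^{-r}c_\lambda^{-1}$, which gives \eqref{eqn:k1}. Acting in the alphabet $X$, we have $D_0\Pi=\Pi\sum_{r\geq0}z^{-r}e_r[X]e_r[Y]$. Applying $(1-D_0)/\kappa$ to \eqref{eqn:k1} then gives \eqref{eqn:k2}.
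\end{proof}

\section{Bundles with a Section}\label{sec:count}

\subsection{}
Let $C$ be a smooth, projective, geometrically connected curve over $\BF_q$, and let the $p_i$ be rational points. In this section and the next, $g$ and $k$ are arbitrary. Fix integers $N\geq r$. All series are taken modulo terms of rank greater than $r$.

A \textbf{parabolic bundle} is a vector bundle $E$ with a chain $0=F_0\subset F_1\subset...\subset F_N=E|_{p_i}$ at each $p_i$. Repetitions are allowed, and morphisms must preserve the chains. With $X_i=x_{i,1}+...+x_{i,N}$, set:
$$
\wt(E)=z^{\deg E}\prod_{i,j}x_{i,j}^{\dim F_j/F_{j-1}\text{ at }p_i}
$$
This weight is multiplicative in exact sequences.

Parabolic bundles are the vector bundles on an orbifold curve, whose canonical bundle we denote by $\omega$. Serre duality \cite{Y} states that $\Ext^1(A,B)^*=\Hom(B,A\otimes\omega)$. The latter space consists of the maps $B\to A\otimes L$ whose residues send $F_j$ into $F_{j-1}$.

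A \textbf{nilpotent pair} is a parabolic bundle with a nilpotent endomorphism $\theta$. We write $\Hom_\theta$, $\Ext^1_\theta$ and $\Aut_\theta$ for the groups computed in the category of pairs.

\begin{lemma}\label{lem:serre}
For nilpotent pairs $A$ and $B$, we have:
$$
\frac{|\Ext^1_\theta(A,B)|}{|\Hom_\theta(A,B)|}=|\Hom_\theta(B,A\otimes\omega)|
$$
\end{lemma}

\begin{proof}
There is an exact sequence:
$$
0\to\Hom_\theta(A,B)\to\Hom(A,B)\xrightarrow{[\theta,\cdot]}\Hom(A,B)\to\Ext^1_\theta(A,B)\to\Ext^1(A,B)\xrightarrow{[\theta,\cdot]}\Ext^1(A,B)
$$
Hence the left side is the order of the kernel of the last arrow. That kernel has the same order as the kernel of the transposed map, which is $\Hom_\theta(B,A\otimes\omega)$.
\end{proof}

\subsection{}
Call a bundle \textbf{bounded} if all its nonzero quotient bundles have slope at least $-r\max(1,\deg L)$. This class is closed under quotient bundles and extensions, and it contains finitely many bundles of each rank and degree. For $\nu\in\{0,1\}$, define:
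\begin{equation}\label{eqn:Z}
Z^\nu=\sum_{(E,\theta)\text{ bounded}}\frac{|H^0(E)|^\nu\,\wt(E)}{|\Aut_\theta E|}
\end{equation}
where the sum runs over isomorphism classes of nilpotent pairs.

\subsection{}\label{sub:config}
We now define the local series. Let $O=\BF_q[[\varpi]]$. For a partition $\lambda$, put $R_i=O[\theta]/\theta^{\lambda_i}$, and let $\pi:R_i[\varpi^{-1}]\to R_{i+1}[\varpi^{-1}]$ be the projection. A \textbf{configuration} of shape $\lambda$ consists of $\theta$-stable lattices:
$$
\varpi M^i=M^i_0\subset M^i_1\subset...\subset M^i_N=M^i\subset R_i[\varpi^{-1}]
$$
such that $1\in M^1$ and $\varpi\pi(M^i_j)\subset M^{i+1}_{j-1}$ for all $i$ and all $1\leq j\leq N$. These conditions force $M^i\supset\varpi^{i-1}R_i$, so the following sum makes sense:
$$
F_\lambda[X]=\sum_{\text{configurations}}\ \prod_iz^{[M^i:R_i]}\prod_{i,j}x_j^{\dim M^i_j/M^i_{j-1}}
$$
Here $[M^i:R_i]\in\mathbb Z$ is the relative length. We do not yet claim that $F_\lambda$ is symmetric. Put:
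$$
G_\lambda(q,z)=F_\lambda(0,...,0,1)\in1+z\mathbb Z[[z]]
$$
This series counts $\theta$-stable lattices with $1\in M^1$ and $\pi(M^i)\subset M^{i+1}$.

\begin{proposition}\label{prop:euler}
We have:
$$
\frac{Z^1}{Z^0}=\sum_\lambda z^{(2-2g)n(\lambda)}\prod_{c\notin D}G_\lambda(q^{\deg c},z^{\deg c})\prod_{i=1}^kF_\lambda[X_i]
$$
where $c$ runs over the closed points of $C$.
\end{proposition}

\begin{proof}
Let $A$ be either a nilpotent pair or the free object $\CO[\theta]$, for which $\Hom_\theta(\CO[\theta],E)=H^0(E)$. Define $Z(A)$ by \eqref{eqn:Z}, with $|\Hom_\theta(A,E)|$ in place of $|H^0(E)|^\nu$. Thus $Z(0)=Z^0$ and $Z(\CO[\theta])=Z^1$.

Given a map $A\to E$, let $E'$ be the saturation of its image and let $E''=E/E'$. In this way, pairs $E$ with a map from $A$ correspond to exact sequences $0\to E'\to E\to E''\to0$ with a generically surjective map $A\to E'$. For fixed $E'$ and $E''$, the groupoid of such sequences has cardinality:
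$$
\frac{|\Ext^1_\theta(E'',E')|}{|\Hom_\theta(E'',E')|\,|\Aut_\theta E'|\,|\Aut_\theta E''|}=\frac{|\Hom_\theta(E'\otimes\omega^{-1},E'')|}{|\Aut_\theta E'|\,|\Aut_\theta E''|}
$$
by Lemma \ref{lem:serre}. If $E'$ is bounded, then $E$ is bounded exactly when $E''$ is. As long as every $E'$ that occurs is bounded, we therefore have:
\begin{equation}\label{eqn:rec}
Z(A)=\sum_{E'}\frac{\#\{A\to E'\text{ generically surjective}\}\,\wt(E')}{|\Aut_\theta E'|}\,Z(E'\otimes\omega^{-1})
\end{equation}

Start with $A=\CO[\theta]$ and iterate. The term $E'=0$ contributes $Z^0$, and every other term increases the total rank, so the process stops. It shows that $Z^1/Z^0$ is the groupoid count, with weight $\prod\wt(E^i)$, of finite sequences of nonzero pairs $E^i$ and generically surjective maps:
$$
\CO[\theta]\to E^1,\qquad E^1\otimes\omega^{-1}\to E^2,\qquad E^2\otimes\omega^{-1}\to E^3,\quad...
$$
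The bundle $E^i$ is generically generated by copies of $L^{1-i}$, and $i\leq r$. It is therefore bounded, which justifies each use of \eqref{eqn:rec}.

Put $M^i=E^i\otimes K^{i-1}$. The maps above identify the generic fiber of $M^i$ with $\BF_q(C)[\theta]/\theta^{\lambda_i}$, for a unique partition $\lambda$, and they become the projections $\pi$. In particular, the sequence has no automorphisms. It is determined by its lattices at all closed points, almost all of which are the standard ones. The conditions on these lattices are those of Subsection \ref{sub:config}: configurations at the $p_i$, and the lattices counted by $G_\lambda$ elsewhere. Finally, $\sum\deg E^i=\sum\deg M^i-(2g-2)n(\lambda)$.
\end{proof}

\section{Describing $F_\lambda$ explicitly}\label{sec:local}

\subsection{}
We will determine $F_\lambda$ by applying Proposition \ref{prop:euler} to the projective line. The idea of recognizing a local factor in this way is Mellit's \cite{M3}. He combines two punctures with a triangularity property. No such property is apparent here, so we use a third puncture to produce the operator $D_0$.

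\begin{lemma}\label{lem:low}
We have $F_\lambda=z^{-n(\lambda)}(s_\lambda+O(z))$.
\end{lemma}

\begin{proof}
The lowest power of $z$ comes from $M^i=\varpi^{i-1}R_i$. The $\theta$-stable subspaces of $R_i/\varpi R_i$ are the ideals $(\theta^b)$. So $M^i_j$ is given by an integer $b^i_j$, with $\lambda_i=b^i_0\geq...\geq b^i_N=0$. The remaining condition reads $b^i_j\geq b^{i+1}_{j-1}$. These are the Gelfand--Tsetlin patterns of shape $\lambda$, counted with their usual weights.
\end{proof}

The next proposition is proved in the Appendix.

\begin{proposition}\label{prop:line}
Let $C=\BP^1$, with alphabets $X$, $Y$ and $(\tau,0,...,0,1)$ at the points $0$, $\infty$ and $1$. Then:
$$
\frac{Z^1}{Z^0}=\Pi\cdot(1+\tau\Gamma)\mod\tau^2
$$
\end{proposition}

\begin{theorem}\label{thm:local}
For every $\lambda$, we have:
$$
F_\lambda=G_\lambda\cdot\tH_\lambda[X;qz,z^{-1}],\qquad G_\lambda=\prod_{\square\in\lambda}\frac1{1-q^az^h}
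$$
\end{theorem}

\begin{proof}
Write $F_\lambda(\tau,0,...,0,1)=G_\lambda(1+b_\lambda\tau+...)$ with $b_\lambda\in\BQ((z))$. Put:
$$
c'_\lambda=z^{2n(\lambda)}\prod_{c\neq0,\infty}G_\lambda(q^{\deg c},z^{\deg c})
$$
Combine Propositions \ref{prop:euler} and \ref{prop:line} with Lemma \ref{lem:kernels}. Summing over the partitions of $r$, we get:
\begin{align}
\sum c'_\lambda F_\lambda[X]F_\lambda[Y]&=\sum c_\lambda\tH_\lambda[X]\tH_\lambda[Y]\label{eqn:t0}\\
\sum c'_\lambda b_\lambda F_\lambda[X]F_\lambda[Y]&=\sum c_\lambda B_\lambda\tH_\lambda[X]\tH_\lambda[Y]\label{eqn:t1}
\end{align}
The tensor on the right of \eqref{eqn:t0} has rank equal to the number of partitions of $r$, and the left side has that many terms. So the $F_\lambda$ span the same space as the $\tH_\lambda$. In other words, they are a basis of the symmetric polynomials of degree $r$ over $\BQ((z))$.

The ratio of the tensors \eqref{eqn:t1} and \eqref{eqn:t0} is an operator on this space, and it is diagonal in both bases. Its eigenvalues $B_\lambda$ are distinct, so each $F_\lambda$ is a multiple of some Macdonald polynomial. By \eqref{eqn:lowH} and Lemma \ref{lem:low}, that polynomial is $\tH_\lambda$. Evaluating at $(0,...,0,1)$ shows that the multiple is $G_\lambda$.

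Now \eqref{eqn:t0} gives $c'_\lambda G_\lambda^2=c_\lambda$, that is:
\begin{equation}\label{eqn:G}
\prod_{c\in\BP^1}G_\lambda(q^{\deg c},z^{\deg c})=\prod_\square\frac1{(1-q^az^h)(1-q^{a+1}z^h)}
\end{equation}
for every prime power $q$. The claimed product also satisfies \eqref{eqn:G}, by the Euler product for the zeta function of $\BP^1$. Suppose the two solutions differ, and let $z^m$ be the lowest order at which they do, over all $q$. Only the $q+1$ rational points contribute to the discrepancy in \eqref{eqn:G} at that order. They all contribute the same nonzero amount, which is a contradiction.
\end{proof}

Let $\zeta_C(y)=\prod_{i=1}^{2g}(1-\alpha_iy)/((1-y)(1-qy))$ be the zeta function of $C$. Proposition \ref{prop:euler} and Theorem \ref{thm:local} yield:

\begin{theorem}\label{thm:count}
The ratio $Z^1/Z^0$ equals:
$$
\Omega_C:=\sum_\lambda z^{(2-2g)n(\lambda)}\prod_{\square\in\lambda}\zeta_C(q^az^h)\prod_{i=1}^k\tH_\lambda[X_i;qz,z^{-1}]
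$$
\end{theorem}

\subsection{}
The coefficients of $\Omega_C$ are polynomials in $q$ and the $\alpha_i$, and we let $\Psi_n$ act on these as variables. Put $u^2=qz$, $v^2=z^{-1}$ and $uv=q^{1/2}$, and specialize every $\alpha_i$ to $q^{1/2}$. Then $\zeta_C(q^az^h)$ becomes $v^{(2-2g)(2l+1)}$ times the factor of $\square$ in \eqref{eqn:omega}. So the term $\lambda$ of $\Omega_C$ becomes $z^{(g-1)|\lambda|}$ times the term $\lambda$ of $\Omega$. In rank $r$, it follows that:
\begin{equation}\label{eqn:compare}
\Log\Omega_C\Big|_{\alpha_i=q^{1/2}}=\frac{z^{1+r(g-1)}\,\BH(u,v)}{(1-z)(1-qz)}
\end{equation}

\section{The Spectral Curves}\label{sec:spec}

\subsection{}\label{sub:generic}
From now on $k\geq1$ and $\deg L>0$, and the characteristic is zero or large. Let $\xi$ consist of $r$ scalars for each $p_i$, with total sum $0$. We call $\xi$ \textbf{generic} if:
\begin{itemize}
\item the $r$ scalars at each point are distinct;
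\item for $0<r'<r$, no choice of $r'$ scalars at each point has total sum $0$.
\end{itemize}

Let $B=\bigoplus_{j=1}^rH^0(L^j)$ be the Hitchin base. Each $b\in B$ defines a spectral curve $\Sigma_b$ in the total space of $L$. Its arithmetic genus is:
$$
e=1+r(g-1)+\binom r2\deg L
$$
Since $H^1(L^j(-D))=0$ for $j\geq2$, the curves whose fibers over the $p_i$ are given by $\xi$ form an affine space $B_\xi$. By Riemann--Roch, its dimension is $e$.

If $\xi$ is generic, all these curves are geometrically integral. Indeed, they are \'etale over $D$, hence reduced, and a component of degree $r'<r$ would contradict the residue theorem. We write $\CH_{n,\xi}\to B_\xi$ for their relative Hilbert scheme of $n$ points.

\subsection{}
Over $\BF_q$, we only require the characteristic polynomial of $\xi$ at each $p_i$ to be rational. It defines a regular semisimple conjugacy class $\mathsf O_i\subset\mathfrak{gl}_r(\BF_q)$.

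Index the irreducible factors of these $k$ polynomials by a set $S=S_1\sqcup...\sqcup S_k$. The factor $\beta$ has degree $\rho_\beta$ and a root $\xi_\beta\in\BF_{q^{\rho_\beta}}$. For $\beta\in S_i$, write $p^\beta_m=p_m[X_i]$. Put:
$$
p_\rho=\prod_\beta p^\beta_{\rho_\beta},\qquad\sgn(\rho)=\prod_\beta(-1)^{\rho_\beta-1}
$$

\begin{proposition}\label{prop:hilb}
For generic $\xi$, we have:
$$
\sum_nz^n\,|\CH_{n,\xi}(\BF_q)|=\sgn(\rho)\,q^ez^{e-1-r(g-1)}\,\langle\Log\Omega_C,p_\rho\rangle
$$
\end{proposition}

The proof is the Fourier transform argument of \cite{CV} and \cite{HLR}, with the number of sections inserted. We first state its two ingredients.

Fix a nontrivial character $\psi$ of $\BF_q$. Let $\theta\in\mathfrak{gl}_r(\BF_q)$, and let $f$ be a closed point of $\mathbb A^1$. The $f$-primary part of $\theta$ is a vector space over $\BF_{q^{\deg f}}$, with a nilpotent operator. Let $\Phi_{\theta,f}[X]$ be the sum of $\prod x_j^{\dim F_j/F_{j-1}}$ over the stable chains in this space. It is a symmetric function, whose pairings with power sums are the Green polynomials.

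The theorem of Springer and Kazhdan (see \cite{K}, \cite{L}) expresses the Fourier transform of a regular semisimple class by Deligne--Lusztig induction. In our notation it reads:
\begin{equation}\label{eqn:kazhdan}
\sum_{y\in\mathsf O_i}\psi(\operatorname{tr}y\theta)=\pm q^{\binom r2}\sum_\gamma\psi\Big(\sum_\beta\Tr\gamma_\beta\xi_\beta\Big)\prod_f\Big\langle\Phi_{\theta,f},\prod_{\gamma_\beta\in f}p_{\rho_\beta/\deg f}\Big\rangle
\end{equation}
Here $\gamma$ runs over $\prod_{\beta\in S_i}\BF_{q^{\rho_\beta}}$, the traces are taken down to $\BF_q$, and the sign is $\prod_{\beta\in S_i}(-1)^{\rho_\beta-1}$. The second ingredient is proved in the Appendix.

\begin{lemma}\label{lem:mob}
Let $Z_1,Z_2,...$ be symmetric series with constant term $1$, each of whose terms has the same degree in $X_1,...,X_k$. If $\xi$ is generic and $\gamma$ runs over $\prod_{\beta\in S}\BF_{q^{\rho_\beta}}$, then:
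$$
\sum_\gamma\psi\Big(\sum_\beta\Tr\gamma_\beta\xi_\beta\Big)\prod_f\Big\langle Z_{\deg f},\prod_{\gamma_\beta\in f}p^\beta_{\rho_\beta/\deg f}\Big\rangle=q\sum_n\frac{\mob(n)}n\langle\Psi^X_n\log Z_n,p_\rho\rangle
$$
where $\Psi_n^X$ acts on the alphabets only.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:hilb}]
Consider triples $(E,\phi,\sigma)$, where $E$ has rank $r$, the map $\phi:E\to E\otimes L$ has residues in the $\mathsf O_i$, and $0\neq\sigma\in H^0(E)$. By \cite{BNR}, such a triple is a torsion-free sheaf $\mathcal F$ of rank one on some $\Sigma_b$, with an injection $\CO\to\mathcal F$.

Since $\Sigma_b$ is Gorenstein, dualizing identifies these data with ideals $\mathcal F^\vee\subset\CO$. The colength of the ideal is $n=\deg E+\binom r2\deg L$. The bundle $E$ is bounded, as it contains $\bigoplus_{j<r}L^{-j}$. So the left side of the proposition equals $z^{e-1-r(g-1)}(I^1-I^0)$, where:
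$$
I^\nu=\sum_{E\text{ bounded of rank }r}\frac{|H^0(E)|^\nu z^{\deg E}}{|\Aut E|}\,\#\{\phi\text{ with residues in }\mathsf O_i\}
$$

By Serre duality, a tuple $(y_i)$ is the residue of some $\phi$ if and only if $\sum\operatorname{tr}(y_i\theta|_{p_i})=0$ for all $\theta\in\End E$. In that case, the number of such $\phi$ is $|H^0(\End E\otimes K)|=q^{r^2(g-1)}|\End E|$. Hence:
$$
\#\{\phi\}=q^{r^2(g-1)}\sum_{\theta\in\End E}\ \prod_i\sum_{y\in\mathsf O_i}\psi(\operatorname{tr}y\,\theta|_{p_i})
$$

Insert \eqref{eqn:kazhdan}. By the Jordan decomposition, $(E,\theta)$ is a direct sum over $f$ of direct images of bundles with a nilpotent endomorphism on $C\otimes\BF_{q^{\deg f}}$. Direct image multiplies degrees by $\deg f$. It preserves boundedness and the set of sections.

Let $Z^\nu_n$ be the series \eqref{eqn:Z} over $\BF_{q^n}$, with $z$ replaced by $z^n$. We have shown that $I^\nu$ is $\sgn(\rho)q^{r^2(g-1)+k\binom r2}=\sgn(\rho)q^{e-1}$ times the left side of Lemma \ref{lem:mob}, for $Z_n=Z_n^\nu$. By Theorem \ref{thm:count}, we have $\Psi_n^X(\log Z^1_n-\log Z^0_n)=\Psi_n\log\Omega_C$. The proposition follows.
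\end{proof}

\section{The Perverse Filtration}\label{sec:perv}

\subsection{}
We now work over $\BC$, with $\gcd(r,d)=1$. Let $\fg=\mathfrak{gl}_r^k$, with diagonal subalgebra $\ft$ and Weyl group $W=S(r)^k$. The subscript $0$ denotes the hyperplane of total trace zero.

Let $M_L$ be the moduli space of stable pairs $(E,\phi:E\to E\otimes L)$ of rank $r$ and degree $d$. Its Hitchin map to $B$ is proper \cite{Ni}. Let $\CM\to M_L$ parametrize, in addition, complete flags in the $E|_{p_i}$ that are preserved by the residues. The eigenvalues on these flags give maps:
$$
\CM\xrightarrow{\ h\ }\CB=B\times_{\ft/W}\ft_0\longrightarrow\ft_0
$$
The map $h$ is proper, and $\CB\cong\BC^e\times\ft_0$ has fibers $B_\xi$. We write $\CM_\xi$ for the fibers of $\CM$.

\begin{lemma}\label{lem:smooth}
The map $\CM\to\ft_0$ is smooth. For every $\xi$, restriction is an isomorphism $H^j(\CM)\cong H^j(\CM_\xi)$, and these groups are pure of weight $j$.
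\end{lemma}

\begin{proof}
The residues define a map from $M_L$ to the stack $\fg_0/PGL_r^k$. The obstructions to its smoothness lie in $H^2$ of the complex $\End E(-D)\to\End E\otimes K$. The trace-free part of this group is dual to the trace-free endomorphisms of $(E,\phi)$, which vanish by stability. The trace part governs $(\det E,\operatorname{tr}\phi)\in\operatorname{Pic}C\times H^0(L)$, and this space maps smoothly onto the tuples of residues with sum zero. So the residue map is smooth. Since $\CM$ is the pullback of the Grothendieck resolution of $\fg$, it is smooth over $\ft_0$.

Scaling $\phi$ contracts $\CB$ to a point, and $h$ is proper. So $\CM$ and the preimage of every line in $\ft_0$ are semiprojective, and they all have the cohomology of $h^{-1}(0)$. For a smooth semiprojective family over a line, the cohomology is pure and restricts isomorphically to every fiber \cite[Section 1.3]{HR2}.
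\end{proof}

\subsection{}\label{sub:V}
By the decomposition theorem, $Rh_*\BQ\cong\bigoplus_i\CP_i[-i]$, where each $\CP_i[\dim\CB]$ is perverse.

The Grothendieck resolution is small and birational over $\fg\times_{\ft/W}\ft$. So its direct image is the intersection complex, which is $W$-equivariant. By base change, $Rh_*\BQ$ and the $\CP_i$ are $W$-equivariant on $\CB$. We obtain $W$-modules:
$$
V^j_i=H^{j-i}(\CB,\CP_i)
$$

By Lemma \ref{lem:smooth} and the properness of $h$, the complex $Rh_*\BQ$ has no vanishing cycles in the directions of $\ft_0$. The same holds for its summands. Restricting to one hyperplane at a time, we see that $\CP_i|_{B_\xi}[e]$ is perverse for every $\xi$. Moreover, the isomorphism of Lemma \ref{lem:smooth} is a direct sum of restriction maps, and so:
\begin{equation}\label{eqn:const}
V^j_i\xrightarrow{\ \sim\ }H^{j-i}(B_\xi,\CP_i)\qquad\text{for all }\xi\in\ft_0
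\end{equation}
We will use this once for $\xi=0$ and once for generic $\xi$.

\begin{proposition}\label{prop:springer}
Let $W_\mu\subset W$ be the Young subgroup of type $\mu$, and put $\delta=e-e_\mu=\sum_{i,j}\binom{\mu^i_j}2$. Then:
$$
\gr^P_iH^j(M_\mu)\cong\Hom_{W_\mu}\big(\sgn,V^{j+2\delta}_{i+\delta}\big)
$$
\end{proposition}

\begin{proof}
The spaces $\CM_0$ and $M_\mu$ are the pullbacks, under the residue map, of the cotangent bundles of the complete and partial flag varieties. By \cite{BM}, the $W_\mu$-antiinvariant part of the Springer sheaf is the direct image of $\BQ[-2\delta]$ from the cotangent bundle of the partial flag variety.

So the antiinvariant part of $Rh_*\BQ|_{B_0}$ is the direct image of $\BQ_{M_\mu}[-2\delta]$ under the Hitchin map. Its perverse cohomology in degree $i+\delta+e$ is that of $Rh_*\BQ_{M_\mu}$ in degree $i+e_\mu$. Now apply \eqref{eqn:const} with $\xi=0$.
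\end{proof}

\begin{proposition}\label{prop:mac}
For each $n$, there is a dense $W$-stable open set $U\subset\ft_0$ of generic elements with the following property. The varieties $\CH_{n,\xi}$ form a smooth family over $U$, of relative dimension $e+n$. Their $j$-th cohomology is pure of weight $j$, and forms the constant $W$-equivariant local system with fiber:
$$
H^j_n=\bigoplus_{i,b\geq0,\ i+b\leq n}V_i^{j-2b}
$$
\end{proposition}

\begin{proof}
Let $B^\circ\subset B$ be the open set on which the residues are generic. Over $B^\circ$ all spectral curves are integral, so $M_L$ is their relative compactified Jacobian of a fixed degree. This space is smooth. The other degrees are isomorphic to it \'etale locally on $B^\circ$.

For large $n$, the relative Hilbert scheme is a projective bundle over a compactified Jacobian, and is therefore smooth. Smoothness descends from $n+1$ to $n$, by adding a smooth point of the curve away from the given subscheme. In particular, the general spectral curve is smooth.

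We now use the support theorem \cite[Theorem 1]{MiS}, see also \cite{MY}. It says that if a relative Hilbert scheme of integral locally planar curves is smooth, then every summand of its direct image has full support. Taking $n$ large, we see that the $\CP_i$ also have full support over $B^\circ$.

Over the smooth curves, $\CP_i=\wedge^i\CP_1$, and the cohomology of the $n$-th symmetric power is $\bigoplus_{i+b\leq n}\CP_i[-i-2b](-b)$. By the support theorem, the same formula describes the direct image of the relative Hilbert scheme over all of $B^\circ$, as a complex of Hodge modules.

The group $W$ acts freely on the preimage of $B^\circ$ in $\CB$, and the equivariant structure of Subsection \ref{sub:V} is the one given by descent. So we may pull this formula back to $\CB$ equivariantly, and push it forward to $\ft_0$. We conclude by \eqref{eqn:const}, Lemma \ref{lem:smooth}, and generic smoothness and base change.
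\end{proof}

\begin{theorem}\label{thm:char}
For every $w\in W$ of cycle type $\rho$, we have:
$$
\sum_{i,j}\Tr(w,V^j_i)\,s^it^j=\sgn(w)\,(st^2)^e\,\Big\langle\BH\Big(\sqrt s,\frac{-1}{t\sqrt s}\Big),p_\rho\Big\rangle
$$
\end{theorem}

\begin{proof}
Fix $n$. Shrink $U$ so that the family of Proposition \ref{prop:mac} has a relative normal crossings compactification. Spread everything out over a finitely generated ring, and specialize to a finite field $\BF_q$ of large characteristic. The $\ell$-adic cohomology of the family is then geometrically constant and pure. Its fiber is $H^j_n$, with an action of Frobenius that commutes with $W$.

As $q$ is large, for every $m\geq1$ there is a point $\xi\in U(\overline\BF_q)$ with $\Fr^m\xi=w\xi$. Its characteristic polynomials are defined over $\BF_{q^m}$, with factorization type $\rho$. The trace formula and Poincar\'e duality give:
$$
|\CH_{n,\xi}(\BF_{q^m})|=q^{m(e+n)}\sum_j(-1)^j\Tr(w^{\pm1}\Fr^{-m},H^j_n)
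$$
The sign of the exponent will not matter, since $w$ is conjugate to $w^{-1}$.

By Proposition \ref{prop:hilb}, this number is also a fixed polynomial evaluated at $q^m$ and the $\alpha_i^m$. Both expressions are linear combinations of exponential functions of $m$, so their coefficients agree. We may therefore replace every exponential of weight $j$ by the monomial $q^{j/2}$, with $q$ now a formal variable. On the side of Proposition \ref{prop:hilb}, this is the specialization $\alpha_i=q^{1/2}$. Summing over $n$ and using \eqref{eqn:compare}, we obtain:
$$
q^e\sum_{n,j}(qz)^n(-q^{-1/2})^j\Tr(w,H^j_n)=\frac{\sgn(w)\,q^ez^e\,\langle\BH(u,v),p_\rho\rangle}{(1-z)(1-qz)}
$$

Put $s=qz$ and $t=-q^{-1/2}$. Then $z=st^2$, $u=\sqrt s$ and $v=-1/(t\sqrt s)$. By the formula for $H_n^j$, the left side equals:
$$
\frac{q^e\sum_{i,j}\Tr(w,V^j_i)s^it^j}{(1-s)(1-st^2)}
$$
The denominators agree, and the theorem follows.
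\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:par}]
Multiply the formula of Theorem \ref{thm:char} by $\sgn(w)$, and average over $W_\mu$. The average of $p_\rho$ is $\prod_ih_{\mu^i}[X_i]$, so the right side becomes $(st^2)^e\BH_\mu$. By Proposition \ref{prop:springer}, the left side becomes $(st^2)^\delta\sum\dim\gr^P_iH^j(M_\mu)s^it^j$. This proves the first assertion.

Theorem \ref{thm:char} also says that the part of rank $r$ of $\BH(u,-v)$ is:
$$
\sum_{i,j}u^{2i-j}v^{2e-j}\operatorname{ch}(V^j_i\otimes\sgn)
$$
where $\operatorname{ch}$ is the Frobenius characteristic. Its Schur coefficients are thus Laurent polynomials with non-negative integer coefficients. They are polynomials by \cite{M1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $k=1$ and $\mu^1=(r)$. The residue of $\phi$ then vanishes, so $M_\mu$ is the usual moduli space of stable Higgs bundles, and $e_\mu=r^2(g-1)+1$. The $P=W$ theorem of \cite{MaS}, \cite{HMMS} states that non-abelian Hodge theory identifies $P_iH^j(M_\mu)$ with $W_{2i}H^j(M_B)=W_{2i+1}H^j(M_B)$. Now apply Theorem \ref{thm:par}.
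\end{proof}

\section{Appendix}\label{sec:app}

\begin{proof}[Proof of Proposition \ref{prop:line}]
First sum \eqref{eqn:Z} over $\theta$. Each parabolic bundle $E$ then receives the proportion $|\{\theta\text{ nilpotent}\}|/|\Aut E|$, which depends only on the semisimple quotient of $\End E$. There are $q^{m^2-m}$ nilpotent $m\times m$ matrices, and Euler's identity gives:
$$
\sum_{m\geq0}\frac{q^{m^2-m}}{|GL_m(\BF_q)|}\,y^m=\exp\sum_{n\geq1}\frac{y^n}{n(q^n-1)}
$$
By the Krull--Schmidt theorem, $Z^\nu$ is a product over bounded indecomposables $E$. If $\End E=\BF_q$, then the factor of $E$ is the above series at $y=|H^0(E)|^\nu\wt(E)$. Indecomposables without sections cancel in $Z^1/Z^0$.

\smallskip
\emph{The constant term in $\tau$.} Here the chain at $1$ is trivial. By the Birkhoff decomposition, a parabolic bundle with chains at $0$ and $\infty$ is a sum of line bundles $(d,i,j)$. Such a line bundle has degree $d$, and its two chains jump at the steps $i$ and $j$, so its weight is $z^dx_iy_j$. We have:
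$$
\sum_{d\geq0}\frac{q^{d+1}-1}{q-1}\,z^d=\frac1{(1-z)(1-qz)}
$$
Therefore the constant term of $Z^1/Z^0$ is $\Pi$.

\smallskip
\emph{The linear term in $\tau$.} The chain at $1$ is now a line in $E|_1$, and exactly one indecomposable summand carries it. Let us classify such indecomposables. Write $E=\bigoplus_{a=1}^m(d_a,i_a,j_a)$, and let the line be spanned by $(v_1,...,v_m)$. Put $[P]=1$ if $P$ holds and $[P]=0$ otherwise. There is a nonzero map from the summand $a$ to the summand $b$ if and only if:
$$
d_b-d_a\geq[i_b>i_a]+[j_b>j_a]
$$
In that case, there is such a map that does not vanish at $1$.

If some $v_a=0$, then that summand splits off. If all $v_a\neq0$ and there is a nonzero map between two different summands, then an automorphism makes one coordinate zero. So $E$ is indecomposable exactly when all $v_a\neq0$ and there are no maps between different summands. In that case the line is unique up to automorphisms, and the only endomorphisms preserving it are scalars.

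The absence of maps in both directions means that the $i_a$ are distinct, that the $j_a$ are distinct, and that:
$$
d_b-d_a=[j_b>j_a]\qquad\text{whenever }i_a<i_b
$$
Order the summands by increasing $i_a$. The degrees then equal some $d$ for the first $m-c$ summands and $d+1$ for the last $c$, where $0\leq c<m$. The $j_a$ decrease within each of the two groups, and those of the second group exceed those of the first.

Consequently, there is exactly one indecomposable for each choice of the two $m$-element sets $\{i_a\}$, $\{j_a\}$ and of the total degree $md+c$. It has $h^0(E)=\max(0,\deg E+m)$. The coefficient of $\tau$ in $Z^1/Z^0$ is therefore $\Pi$ times:
$$
\sum_{m\geq1}e_m[X]e_m[Y]\sum_{n\geq1}\frac{q^n-1}{q-1}\,z^{n-m}=\Gamma\qedhere
$$
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:mob}]
Pairing with $\prod p_m$ amounts to applying $\prod m\,\partial/\partial p_m$ and taking the constant term. Write $Z_n=\exp(\log Z_n)$ and apply the Leibniz rule. This gives:
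$$
\prod_f\Big\langle Z_{\deg f},\prod_{\gamma_\beta\in f}p^\beta_{\rho_\beta/\deg f}\Big\rangle=\sum_{\text{set partitions of }S}\ \prod_{\text{blocks }I}T_I(\gamma)
$$
Here $T_I(\gamma)=\langle\log Z_n,\prod_{\beta\in I}p^\beta_{\rho_\beta/n}\rangle$ if the $\gamma_\beta$ with $\beta\in I$ all lie in one closed point of degree $n$, and $T_I(\gamma)=0$ otherwise.

The function $T_I$ vanishes unless $\sum_{\beta\in I\cap S_i}\rho_\beta$ is independent of $i$. It is also unchanged if we add the same $c\in\BF_q$ to all $\gamma_\beta$ with $\beta\in I$. This translation multiplies the character by $\psi(c\sum_{\beta\in I}\Tr\xi_\beta)$. Since $\xi$ is generic, every set partition with more than one block contributes zero.

It remains to sum the character over those $\gamma$ whose entries all lie in one closed point of degree $n$. This requires $n$ to divide every $\rho_\beta$. Write $\gamma_\beta=c^{q^{\epsilon_\beta}}$, where $c\in\BF_{q^n}$ has degree exactly $n$ and $\epsilon\in(\mathbb Z/n)^S$. Each $\gamma$ arises in $n$ ways. For fixed $\epsilon$, the character equals $\psi(\Tr c\eta)$, where:
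$$
\eta=\sum_\beta\big(\Tr_{\BF_{q^{\rho_\beta}}/\BF_{q^n}}\xi_\beta\big)^{q^{-\epsilon_\beta}}
$$

For $n'$ dividing $n$, the trace of $\eta$ to $\BF_{q^{n'}}$ is a sum of $r/n'$ distinct eigenvalues at each puncture. So it vanishes exactly when $n'=1$. Hence the sum of the character over $c\in\BF_{q^{n'}}$ is $q$ if $n'=1$, and $0$ otherwise. By M\"obius inversion, the sum over $c$ of degree exactly $n$ is $q\mob(n)$.

The left side of the lemma is therefore:
$$
q\sum_n\mob(n)\,n^{|S|-1}\Big\langle\log Z_n,\prod_\beta p^\beta_{\rho_\beta/n}\Big\rangle
$$
This equals the right side, because $\langle\Psi^X_nA,p_\rho\rangle=n^{|S|}\langle A,\prod_\beta p^\beta_{\rho_\beta/n}\rangle$ for every series $A$.
\end{proof}

\end{document}
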